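\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=28mm]{geometry}

\newcommand{\Ok}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\m}{\mathfrak m}
\newcommand{\ehk}{e_{\mathrm{HK}}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Limit Hilbert--Kunz multiplicities of surface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Hilbert--Kunz multiplicities of the reductions modulo $p$ of a ring of characteristic zero. Trivedi showed that they converge as $p\to\infty$ for homogeneous ideals in graded domains of dimension two. We prove convergence for every two-dimensional algebra of finite type and every ideal of finite colength. The limit is a rational number, given by a difference of Segre numbers. The multiplicity in characteristic $p$ either equals the limit or exceeds it by an amount comparable to $p^{-2n}$ for some integer $n\geq1$.
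\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $R$ be a finitely generated algebra over a field $k$, and let $I=(f_1,\dots,f_m)$ be an ideal of finite colength. In positive characteristic, the Frobenius map attaches to $I$ a multiplicity which is more sensitive to the singularities of $R$ than the Hilbert--Samuel multiplicity. It originates in work of Kunz, and its existence was proved by Monsky \cite{Mon}.

\begin{df}\label{df:HK}
Assume that $k$ has characteristic $p>0$. For a power $q$ of $p$, put $I^{[q]}=(f_1^q,\dots,f_m^q)$. The \emph{Hilbert--Kunz multiplicity} of $I$ on a finite $R$-module $M$ is
$$\ehk(I,M)=\lim_{q\to\infty}q^{-\dim R}\dim_k\big(M/I^{[q]}M\big).$$
We write $\ehk(I)=\ehk(I,R)$.
\end{df}

The natural way to carry this invariant over to characteristic zero is reduction modulo $p$.

\begin{df}\label{df:model}
Assume that $k$ has characteristic zero. A \emph{model} of $(R,I)$ consists of a finitely generated subring $A\subset k$, a finitely generated $A$-algebra $R_A$ and an ideal $I_A\subset R_A$, such that $R=R_A\otimes_Ak$ and $I=I_AR$. For $\xi\in\Spec A$ we put $R_\xi=R_A\otimes_A\kappa(\xi)$ and $I_\xi=I_AR_\xi$.
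\end{df}

The numbers $\ehk(I_\xi)$ do depend on $\xi$, and it is a long-standing problem whether they converge as the characteristic of $\kappa(\xi)$ tends to infinity; see \cite{Tr2}, \cite{BLM}. Convergence has been proved for diagonal hypersurfaces by Gessel and Monsky \cite{GM}, and for other special classes of rings. Recent work on such limits includes \cite{CR} and \cite{LP}.

In dimension two, Trivedi \cite{Tr2} proved convergence when $R$ is a standard graded domain and $I$ is homogeneous. Her proof uses the formula of \cite{Br2} and \cite{Tr1}, which expresses the multiplicity through the slopes of a vector bundle on a projective curve. The limit is the invariant studied by Brenner in \cite{Br1}. This approach needs the grading, and as far as we know the problem has remained open for general surface singularities. In this paper we solve it in dimension two, and we also determine the order of magnitude of the error.

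\begin{thm}\label{thm:main}
Let $R$ be a finitely generated algebra of dimension two over a field of characteristic zero, and let $I$ be an ideal of finite colength. Then there is a rational number $e_\infty(I)$ with the following property.

For every model there are a dense open set $U\subset\Spec A$ and a constant $C\geq1$ such that, for each $\xi\in U$ of residue characteristic $p>0$, either $\ehk(I_\xi)=e_\infty(I)$, or
\begin{equation}\label{eq:main}
C^{-1}p^{-2n}\leq\ehk(I_\xi)-e_\infty(I)\leq Cp^{-2n}
\end{equation}
for some integer $n=n(\xi)\geq1$. In particular,
$$e_\infty(I)\leq\ehk(I_\xi)\leq e_\infty(I)+C/p^2,$$
and $\ehk(I_\xi)\to e_\infty(I)$ as $p\to\infty$, uniformly on $U$.
\end{thm}

\begin{remark}
(i) The ring $R$ need not be graded, normal or reduced. If $I$ is primary to a maximal ideal with residue field $k$, then $\ehk(I_\xi)$ is the usual Hilbert--Kunz multiplicity in the corresponding local ring of $R_\xi$.\\[2pt]
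(ii) If $k$ is a number field, then $U$ omits only finitely many primes.\\[2pt]
(iii) Our method is specific to surfaces, and we make no claim in higher dimension.
\end{remark}

\begin{ex}
For the maximal ideal at the origin of $x^4+y^4+z^4=0$, the method of Han and Monsky \cite{HM} gives the multiplicity $3$ if $p\equiv\pm1\pmod 8$, and $3+p^{-2}$ if $p\equiv\pm3\pmod8$. Thus both alternatives in Theorem~\ref{thm:main} occur, and the rate $p^{-2}$ is optimal. For cones over plane curves, error terms of the shape \eqref{eq:main} were found by Trivedi \cite{Tr1}.
\end{ex}

The limit can also be computed without leaving characteristic zero, by using symmetric powers in place of Frobenius powers. This substitution is an idea of Brenner and Fischbacher-Weitz; compare \cite{BC}. Let $R[T]_t$ be the module of homogeneous polynomials of degree $t$ in $T_1,\dots,T_m$, and put $\partial_f=\sum f_i\,\partial/\partial T_i$.

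\begin{thm}\label{thm:sym}
If $R$ in Theorem~\ref{thm:main} is reduced, then
$$e_\infty(I)=\lim_{t\to\infty}\frac{m!}{t^m}\dim_k\big(R[T]_{t-1}/\partial_fR[T]_t\big).$$
\end{thm}

Since no grading is required, Theorem~\ref{thm:main} can be applied after adjoining a root of an arbitrary function. This gives the following consequence for the $F$-signature $\mathrm s(R,f^t)$ of pairs, defined by Blickle, Schwede and Tucker \cite{BST}.

\begin{cor}\label{cor:sig}
Let $R$ be a normal Gorenstein domain of dimension two, finitely generated over a field $k$ of characteristic zero. Let $\m$ be a maximal ideal with residue field $k$, let $0\neq f\in\m$, and let $t>0$ be rational. Then there is a rational number $\mathrm s_\infty$ such that, on a dense open subset of the base of any model, the $F$-signatures at $\m_\xi$ satisfy
$$\mathrm s_\infty-C/p^2\leq\mathrm s(R_\xi,f^t)\leq\mathrm s_\infty,$$
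with $C$ independent of $\xi$.
\end{cor}

These results come from a geometric description of the limit. Assume that $k$ is algebraically closed of characteristic zero, that $R$ is a normal domain, and that $I\neq R$. After inverting an element which is a unit modulo $I$, we may assume that $\Spec R$ is smooth outside $V(I)$. Take a projective resolution $X^\circ\to\Spec R$ which is an isomorphism outside $V(I)$, such that $I\Ok_{X^\circ}=\Ok(-Z)$ and the support $E$ of $Z$ has simple normal crossings. The syzygy bundle $S$ is defined by
\begin{equation}\label{eq:syz}
0\longrightarrow S\longrightarrow\Ok_{X^\circ}^{\,m}\xrightarrow{(f_1,\dots,f_m)}\Ok_{X^\circ}(-Z)\longrightarrow0.
\end{equation}
We embed $X^\circ$ as an open subset of a smooth projective surface $X$, and extend $S$ to a vector bundle on $X$.

\begin{thm}\label{thm:geom}
In this situation there exist a finite morphism $\pi:Y\to X$ from a smooth projective surface, such that $D=\pi^{-1}(E)_{\mathrm{red}}$ has smooth components, and a vector bundle $F$ on $Y$ which agrees with $\pi^*S$ outside $D$ and is semistable of degree zero on every component of $D$.

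For any such pair $(\pi,F)$, Theorem~\ref{thm:main} holds with
\begin{equation}\label{eq:limit}
e_\infty(I)=\frac{s_2(F)-s_2(\pi^*S)}{\deg\pi},
\end{equation}
where $s_2=c_1^2-c_2$ is the second Segre number. If these data are defined over $A$, then $n(\xi)$ can be taken to be the least $n$ for which the $n$-th Frobenius pullback of $F_\xi$ fails to be semistable on some component of $D_\xi$. The equality $\ehk(I_\xi)=e_\infty(I)$ holds exactly when there is no such $n$.
\end{thm}

\begin{remark}
Local Chern numbers of bundles on resolutions were introduced by Wahl \cite{W}. The local Euler characteristic used below is his, and so is the idea of optimizing the second Chern class over modifications on covers. The theory was developed by Langer in \cite{La1}, and by means of Frobenius pullbacks in positive characteristic in \cite{La2}. It is continued in the recent preprint \cite{La3}, which also uses second Segre classes of reflexive sheaves.

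We claim no priority for the existence of $F$, which belongs to this theory, and we give a direct proof of it. Removing instability by modifications along a divisor goes back to Langton \cite{Lt}. What we add is the comparison of one such bundle in characteristic zero with all of its reductions.
\end{remark}

Section~\ref{sec:segre} records the formulas for characteristic numbers that we need, and Section~\ref{sec:prel} treats local Euler characteristics. The bundle $F$ is constructed in Section~\ref{sec:mod}. Theorems~\ref{thm:main} and~\ref{thm:geom} and Corollary~\ref{cor:sig} are proved in Section~\ref{sec:red}, and Theorem~\ref{thm:sym} in Section~\ref{sec:sym}.

\section{Segre numbers}\label{sec:segre}

\noindent Let $X$ be a smooth connected projective surface over an algebraically closed field, and let $F$ be a vector bundle of rank $r$ on $X$. We use the numbers $s_2(F)=c_1(F)^2-c_2(F)$ and $\ch_2(F)=\frac12c_1(F)^2-c_2(F)$. They satisfy
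\begin{equation}\label{eq:segre}
s_2(F)=\ch_2(F)+\tfrac12c_1(F)^2,
\end{equation}
and the Riemann--Roch theorem reads
\begin{equation}\label{eq:RR}
\chi(X,F)=\ch_2(F)-\tfrac12c_1(F)\cdot K_X+r\chi(X,\Ok_X).
\end{equation}
The Segre number is the top self-intersection of $\Ok(1)$ on the bundle $\PP(F)$ of one-dimensional quotients. Asymptotic Riemann--Roch on $\PP(F)$ therefore gives
\begin{equation}\label{eq:symRR}
\chi(X,\Sym^tF)=s_2(F)\frac{t^{r+1}}{(r+1)!}+O(t^r).
\end{equation}

In characteristic $p$, we write $F^{(q)}$ for the pullback of $F$ under the $q$-th power Frobenius map. Then $c_1(F^{(q)})=qc_1(F)$ and $\ch_2(F^{(q)})=q^2\ch_2(F)$, so that
\begin{equation}\label{eq:frobRR}
\chi(X,F^{(q)})=\ch_2(F)q^2+O(q).
\end{equation}

Finally, let $F\subset F'$ be vector bundles whose quotient is a vector bundle $Q$ of rank $u$ on a smooth, possibly disconnected, curve $\Gamma\subset X$. Grothendieck--Riemann--Roch for the inclusion of $\Gamma$ gives
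\begin{equation}\label{eq:elem}
\ch_2(F')-\ch_2(F)=\deg Q-\tfrac u2\,\Gamma^2.
\end{equation}

\section{Preliminaries}\label{sec:prel}

\noindent We keep the surface $X$ of Section~\ref{sec:segre}, in arbitrary characteristic. Let $E=\sum E_i$ be a reduced divisor with smooth irreducible components, contained in an open set $X^\circ$. We assume that there is a proper morphism from $X^\circ$ to an affine scheme of finite type, which is quasi-finite outside $E$, and for which $E$ is the preimage of a finite set of closed points. This assumption is inherited by finite covers.

By Stein factorization, $B=H^0(X^\circ,\Ok)$ is a finitely generated normal domain, and $X^\circ\to\Spec B$ contracts $E$ and is an isomorphism elsewhere. Hence the matrix $(E_i\cdot E_j)$ is negative definite, $H^0(X^\circ\setminus E,\Ok)=B$, and coherent sheaves on $X^\circ$ have no $H^2$.

\begin{df}
A \emph{modification} of a vector bundle $F$ on $X$ is a vector bundle $F'$ on $X$ together with an isomorphism $F'\cong F$ over $X\setminus E$. Following Wahl \cite{W}, the \emph{local Euler characteristic} of $F$ is
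$$\chi_E(F)=\dim\frac{H^0(X^\circ\setminus E,F)}{H^0(X^\circ,F)}+\dim H^1(X^\circ,F).$$
\end{df}

This is a non-negative number. The first lemma shows that it is finite, and that it is small if $F$ is nearly semistable of degree zero along $E$. By the \emph{slopes} of a bundle on a smooth curve we mean those of its Harder--Narasimhan quotients.

\begin{lma}\label{lma:bound}
If $F$ has rank $r$ and all slopes of the bundles $F|_{E_i}$ lie in $[-b,b]$, then
$$\chi_E(F)\leq Cr(b+1)^2,$$
where $C$ depends only on the intersection matrix and on the genera $g_i$ of the $E_i$.
\end{lma}

\begin{proof}
Every effective divisor $L\neq0$ supported on $E$ has a component $E_i$ with $L\cdot E_i<0$, since $L^2<0$. This has two consequences for a vector bundle $H$.

First, if all slopes of the $H|_{E_i}$ are at most $0$, then every section of $H$ over $X^\circ\setminus E$ extends to $X^\circ$. Indeed, it is a section of some $H(L)$ with $L$ effective. If $L\neq0$ and $E_i$ is as above, then $H(L)|_{E_i}$ has no sections, so we may replace $L$ by $L-E_i$.

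Second, if the slopes of each $H|_{E_i}$ are at least $K_X\cdot E_i$, then $H^1(X^\circ,H)=0$. Indeed, for $L$ and $E_i$ as above, the first term of
$$0\to H(E_i-L)|_{E_i}\to H|_L\to H|_{L-E_i}\to0$$
has slopes greater than $K_X\cdot E_i+E_i^2=2g_i-2$, and so it has no $H^1$. By induction $H^1(H|_L)=0$ for all $L$, and the theorem on formal functions gives the claim.

Fix an effective divisor $W$ supported on $E$ with $W\cdot E_i\leq-1$ for all $i$. It exists by negative definiteness, and can be chosen in terms of the intersection matrix. Put $n=\lceil b\rceil+1+\max_i|K_X\cdot E_i|$. The first observation applies to $F(nW)$ and the second to $F(-nW)$. Hence
$$\chi_E(F)\leq h^0\big(F(nW)/F\big)+h^1\big(F/F(-nW)\big).$$
Both quotients have filtrations with $O(n)$ steps of the form $F(L)|_{E_i}$, where $-nW\leq L\leq nW$. The slopes of these bundles are $O(n)$. A bundle of rank $r$ on a curve with slopes at most $c\geq0$ has at most $r(c+1)$ independent sections, since no non-zero section vanishes to order greater than $c$ at a point. Together with Serre duality, this shows that each step contributes $O(rn)$.
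\end{proof}

Under modifications, the change in $\chi_E$ is computed by Chern numbers.

\begin{lma}\label{lma:invariance}
If $F'$ is a modification of $F$, then
\begin{equation}\label{eq:invariance}
\chi_E(F')+\chi(X,F')=\chi_E(F)+\chi(X,F).
\end{equation}
Moreover, $\ch_2(F')$ is bounded from above as $F'$ runs through the modifications of $F$.
\end{lma}

\begin{proof}
Both bundles contain $F(-nE)$ for large $n$, so for \eqref{eq:invariance} we may assume that $F\subset F'$. The quotient $Q$ is supported on $E$, and on $X^\circ$ we have the exact sequence
$$0\to H^0(F')/H^0(F)\to H^0(Q)\to H^1(F)\to H^1(F')\to H^1(Q)\to0.$$
Thus $\chi_E(F)-\chi_E(F')=\chi(Q)=\chi(X,F')-\chi(X,F)$.

Since $\chi_E\geq0$, it follows that $\chi(X,F')$ is bounded from above. The same holds for the dual bundles. By \eqref{eq:RR},
$$2\ch_2(F')=\chi(X,F')+\chi(X,F'^*)-2r\chi(X,\Ok_X),$$
which proves the second assertion.
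\end{proof}

The next lemma links $\chi_E$ to the colengths in the introduction.

\begin{lma}\label{lma:colength}
Let $0\to H\to\Ok^u\to\Ok(-L)^v\to0$ be an exact sequence on $X^\circ$, where $L$ is effective and supported on $E$. Then the cokernel of the induced map $B^u\to B^v$ has dimension
$$\chi_E(H)+v\chi_E(\Ok(-L))-u\chi_E(\Ok).$$
\end{lma}

\begin{proof}
A section of $H$ over $X^\circ\setminus E$ extends as a section of $\Ok^u$, and the extension still lies in the kernel $H$. Thus $\chi_E(H)=h^1(H)$ and $\chi_E(\Ok)=h^1(\Ok)$, with cohomology taken on $X^\circ$. By the long exact sequence, the cokernel of $B^u\to H^0(\Ok(-L))^v$ has dimension
$$h^1(H)-uh^1(\Ok)+vh^1(\Ok(-L)).$$
Adding $v\dim\big(B/H^0(\Ok(-L))\big)$ gives the formula.
\end{proof}

We end this section with three known results. The first is Kawamata's covering lemma; see \cite[Proposition~4.1.12]{Laz}.

\begin{prop}\label{prop:cover}
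Assume that the characteristic is zero and that $E$ has simple normal crossings. For every $N\geq1$ there is a finite morphism $\pi:Y\to X$ from a smooth connected projective surface such that $\pi^*E_i=ND_i$, where the $D_i$ are smooth, possibly disconnected, and $\sum D_i$ has simple normal crossings.
\end{prop}

We call such a map a \emph{cover of level} $N$. The second result is a weak form of an estimate of Shepherd-Barron \cite{SB}; see also \cite{Sun}.

\begin{prop}\label{prop:SB}
Let $V$ be a semistable bundle of rank $r$ and slope $\mu$ on a smooth projective curve of genus $g$ in characteristic $p$. Then all slopes of $V^{(p)}$ lie in $[p\mu-2rg,\,p\mu+2rg]$.
\end{prop}

The third is the additivity of the multiplicity; see \cite{Mon} and \cite[Section~3]{Hu}.

\begin{prop}\label{prop:add}
In the situation of Definition~\ref{df:HK}, the function $M\mapsto\ehk(I,M)$ is additive in short exact sequences, and it vanishes on modules of dimension less than $\dim R$.
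\end{prop}

\section{Semistable modifications}\label{sec:mod}

\noindent In this section the characteristic is zero, $E$ has simple normal crossings, and $S$ is any vector bundle of rank $r$ on $X$. We look for a modification of $S$ with maximal $\ch_2$, allowing poles of fractional order along $E$.

\begin{df}
A \emph{flagged modification} $P$ of $S$ consists of a modification $H$ of $S$ and, for each $i$, a full flag of subbundles
$$0=G_{i,0}\subset G_{i,1}\subset\dots\subset G_{i,r}=H|_{E_i}.$$
We put $\gamma_{i,l}=\deg(G_{i,l}/G_{i,l-1})$. A local frame $e_1,\dots,e_r$ of $H$ is \emph{adapted} along $E_i$ if the restrictions of $e_1,\dots,e_l$ span $G_{i,l}$ for every $l$.
\end{df}

Near a point $x\in E_i\cap E_j$, $i\neq j$, there is a frame which is adapted along $E_i$ and, after reordering, along $E_j$. Indeed, by the Bruhat decomposition, the two flags in the fibre at $x$ have a common adapted basis. Extend each basis vector along each branch, inside the smallest member of the flag that contains it. The two extensions glue on $E_i\cup E_j$ and lift to a local section of $H$. We write $w_{i,x}(l)$ for the position along $E_j$ of the vector which has position $l$ along $E_i$. Thus $w_{j,x}=w_{i,x}^{-1}$.

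Let $\Delta$ be the polytope of all systems of real weights $a=(a_{i,l})$ with
$$1\geq a_{i,1}\geq\dots\geq a_{i,r}\geq0\qquad\text{for all }i.$$
Suppose that $a\in\Delta$ has entries in $\frac1N\Z$. Let $\pi:Y\to X$ be a cover of level $N$, and let $z_i$ denote a local equation of $D_i$. We define a modification $H_a$ of $\pi^*H$ by the local frames
\begin{equation}\label{eq:frames}
\tilde e_l=z_i^{-Na_{i,l}}\pi^*e_l\qquad\text{and}\qquad
\tilde e_l=z_i^{-Na_{i,l}}z_j^{-Na_{j,w_{i,x}(l)}}\pi^*e_l,
\end{equation}
the first over the smooth points of $E$ on $E_i$, and the second over $x\in E_i\cap E_j$.

It is enough to check that these frames define the same sheaf away from the nodes, because vector bundles on a smooth surface are determined outside a finite set. Two adapted frames differ by a matrix which is triangular along $E_i$. Hence
\begin{equation}\label{eq:change}
\tilde e_l'=\sum_{u\leq l}c_{ul}\,z_i^{N(a_{i,u}-a_{i,l})}\tilde e_u+\sum_{u>l}c_{ul}\,z_i^{N(1+a_{i,u}-a_{i,l})}\tilde e_u
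\end{equation}
with regular coefficients $c_{ul}$, and all exponents are non-negative. So $H_a$ is well defined.

The following is the usual formula for the parabolic Chern character, cf.\ \cite{Moc}.

\begin{lma}\label{lma:chern}
If $d=\deg\pi$, then $\ch_2(H_a)=d\,\Phi_P(a)$, where
$$\Phi_P(a)=\ch_2(H)+\sum_{i,l}\gamma_{i,l}a_{i,l}+\frac12\sum_{i,l}E_i^2a_{i,l}^2+\sum_{j<i}\ \sum_{x\in E_i\cap E_j}\ \sum_la_{i,l}a_{j,w_{i,x}(l)}.$$
\end{lma}

\begin{proof}
We pass from $\pi^*H$ to $H_a$ by treating $D_1,D_2,\dots$ in turn. Along $D_i$ we proceed in steps $t=1,\dots,N$, where after step $t$ the vector $\pi^*e_l$ has a pole of order $\min(t,Na_{i,l})$.

Let $u$ be the number of indices $l$ with $Na_{i,l}\geq t$. The quotient at step $t$ is a bundle of rank $u$ on $D_i$. Away from the nodes it is $\pi^*G_{i,u}\otimes\Ok(tD_i)|_{D_i}$. At the nodes, its frame has the poles already introduced along the $D_j$ with $j<i$. Since $D_i\to E_i$ has degree $d/N$, the quotient has degree
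$$\frac dN\sum_{l\leq u}\Big(\gamma_{i,l}+\sum_{j<i}\sum_{x\in E_i\cap E_j}a_{j,w_{i,x}(l)}\Big)+utD_i^2.$$
We apply \eqref{eq:elem} and sum over $t$. The index $l$ contributes for $t\leq Na_{i,l}$, and
$$\sum_{t=1}^{Na_{i,l}}\big(t-\tfrac12\big)D_i^2=\tfrac12N^2a_{i,l}^2D_i^2=\tfrac d2\,a_{i,l}^2E_i^2.$$
This gives the formula.
\end{proof}

There are infinitely many flagged modifications, but their maximal values form a discrete set.

\begin{lma}\label{lma:max}
The supremum of $\Phi_P(a)$, over all flagged modifications $P$ of $S$ and all $a\in\Delta$, is attained at a pair $(P,a)$ with $a$ rational.
\end{lma}

\begin{proof}
The quadratic part of $\Phi_P$ depends on $P$ only through the permutations $w_{i,x}$, so it belongs to a finite set of quadratic forms. Let $|a_i|$ be the Euclidean norm of $(a_{i,1},\dots,a_{i,r})$. By the Cauchy--Schwarz inequality, the quadratic part is at most $\frac12\big(\sum|a_i|E_i\big)^2$. It is therefore negative definite.

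The vertices of $\Delta$ have integer entries. By Lemma~\ref{lma:chern} with $N=1$ and $Y=X$, the value of $\Phi_P$ at a vertex is $\ch_2$ of a modification of $S$. These values are bounded from above by Lemma~\ref{lma:invariance}. The affine part of $\Phi_P$ takes its maximum at a vertex, and the quadratic part is uniformly bounded on $\Delta$. Hence the supremum is finite.

For fixed $P$, the maximum point of $\Phi_P$ lies in the relative interior of a face of $\Delta$. It is the unique critical point of $\Phi_P$ on the affine span of that face. It thus solves a non-singular linear system whose matrix belongs to a finite set of integer matrices, and whose right-hand side is integral. By Cramer's rule, its entries lie in $\frac1N\Z$ for an integer $N$ independent of $P$. The numbers $\max_\Delta\Phi_P$ then lie in $\frac1{2N^2}\Z$. Being bounded from above, they have a largest element.
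\end{proof}

We can now construct the bundle in Theorem~\ref{thm:geom}.

\begin{prop}\label{prop:flat}
Let $(P,a)$ be as in Lemma~\ref{lma:max}, with the entries of $a$ in $\frac1N\Z$, and let $\pi$ be a cover of level $N$. Then $F=H_a$ is semistable of degree zero on every irreducible component of $\sum D_i$.
\end{prop}

\begin{proof}
The dual bundle $F^*$ is associated with $H^*(-E)$, the annihilator flags and the weights $1-a_{i,r+1-l}$. Duality preserves $\ch_2$, so by Lemma~\ref{lma:chern} these data are maximizing for $S^*$. It is therefore enough to prove, for every maximizing pair, that all slopes of $F|_\Gamma$ are at most zero whenever $\Gamma$ is a component of some $D_i$.

We may assume that $a_{i,1}<1$. Indeed, suppose that exactly the first $u$ weights along $E_i$ equal $1$, and let $x_i$ be a local equation of $E_i$. Replace $H$ by the modification which at the generic point of $E_i$ has the ordered frame
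$$e_{u+1},\dots,e_r,\ e_1/x_i,\dots,e_u/x_i.$$
Give it the flag defined by this frame and the weights $a_{i,u+1},\dots,a_{i,r},0,\dots,0$. Keep the other flags at the generic points of their curves, and extend all flags by saturation. The bundle $F$ does not change, so the new pair is again maximizing by Lemma~\ref{lma:chern}.

Now only the terms with $u\leq l$ and $a_{i,u}=a_{i,l}$ survive in \eqref{eq:change} modulo $z_i$. Hence $F|_\Gamma$ is a direct sum of bundles $F_c$, one for each value $c$ of the weights along $E_i$. Fix $c$, let $u<l\leq v$ be the indices with $a_{i,l}=c$, and put $V=G_{i,v}/G_{i,u}$.

Choose a Galois cover of smooth curves $\rho:\Gamma'\to E_i$ which factors through $\Gamma$. By \eqref{eq:frames}, the pullback of $F_c$ to $\Gamma'$ is $\widetilde V\otimes\mathcal L$. Here $\mathcal L$ is the pullback of $\Ok(NcD_i)$, which has degree $cE_i^2\deg\rho$. The bundle $\widetilde V$ consists of the rational sections of $\rho^*V$ which are regular away from the nodes, and whose expansion $\sum h_l\rho^*e_l$ at a point $y$ over $x\in E_i\cap E_j$ satisfies
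$$\ord_y(h_l)\geq-a_{j,w_{i,x}(l)}\ord_y(\rho^*x).$$
These conditions are invariant under the Galois group. So the maximal destabilizing subbundle $\widetilde V'\subset\widetilde V$ is invariant as well. By Galois descent, its generic fibre comes from a subbundle $V'\subset V$, of rank $s$, say.

Change the flag between $G_{i,u}$ and $G_{i,v}$ so that $G_{i,u+s}/G_{i,u}=V'$. The weights are constant in this range, so $F$ is unchanged, and the new pair, still denoted by $(P,a)$, is maximizing. In the new adapted frames, $\widetilde V'$ is spanned by the frame vectors with $u<l\leq u+s$. Therefore
$$\frac{\deg(\widetilde V'\otimes\mathcal L)}{\deg\rho}
=\sum_{l=u+1}^{u+s}\Big(\gamma_{i,l}+cE_i^2+\sum_{j\neq i}\sum_{x\in E_i\cap E_j}a_{j,w_{i,x}(l)}\Big)
=\sum_{l=u+1}^{u+s}\frac{\partial\Phi_P}{\partial a_{i,l}}(a).$$
We have $c<1$, and $c<a_{i,u}$ if $u\geq1$. We can thus increase $a_{i,u+1},\dots,a_{i,u+s}$ by the same small amount without leaving $\Delta$. By maximality, the last sum is at most zero. So all slopes of $\widetilde V\otimes\mathcal L$, and hence of $F_c$, are at most zero.
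\end{proof}

\section{Reduction modulo $p$}\label{sec:red}

\noindent We return to the setting of Theorem~\ref{thm:geom}. The Hilbert--Kunz function splits into a Chern number, which is constant in families, and a local Euler characteristic, which measures the instability of the Frobenius pullbacks of $F$.

\begin{proof}[Proof of Theorem~\ref{thm:geom}]
The pair $(\pi,F)$ exists by Proposition~\ref{prop:flat}. Fix any such pair. Put $d=\deg\pi$, $r=m-1$, $Y^\circ=\pi^{-1}(X^\circ)$, $S_Y=\pi^*S$ and $Z_Y=\pi^*Z$, and define $e_\infty(I)$ by \eqref{eq:limit}. This is a rational number. The results of Section~\ref{sec:prel} apply to $(Y,Y^\circ,D)$.

We have $\det F=\det S_Y\otimes\Ok(L)$ with $L$ supported on $D$, and $\det S_Y=\Ok(Z_Y)$ on $Y^\circ$ by \eqref{eq:syz}. Since $F$ has degree zero on all components of $D$, negative definiteness gives $L=-Z_Y$. Thus $c_1(F)^2-c_1(S_Y)^2=-Z_Y^2$, and \eqref{eq:segre} yields
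\begin{equation}\label{eq:limit2}
d\,e_\infty(I)=\ch_2(F)-\ch_2(S_Y)-\tfrac12Z_Y^2.
\end{equation}
The ring $B=H^0(Y^\circ,\Ok)$ is a finite $R$-module of rank $d$. Choose an exact sequence
\begin{equation}\label{eq:rank}
0\to R^d\to B\to Q\to0,\qquad\dim Q\leq1.
\end{equation}

We are free to replace $A$ by a larger finitely generated subring $A'\subset k$. Indeed, by Chevalley's theorem the image of a dense open subset of $\Spec A'$ contains a dense open subset of $\Spec A$, and Hilbert--Kunz multiplicities are unchanged by extension of the ground field. We therefore spread out all of the data over $A$. After localizing $A$, the following holds at every geometric point $\xi$.
\begin{enumerate}
\item $Y_\xi$ is a smooth connected projective surface, and $Y_\xi^\circ\to\Spec R_\xi$ is proper. The preimage of the finite set $V(I_\xi)$ is $D_\xi$, and the map is finite over the complement of this set.
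\item The components of $D$ remain smooth and irreducible, with the same genera and intersection numbers. The numbers on the right-hand side of \eqref{eq:limit2} are unchanged.
\item The pullback of \eqref{eq:syz} and the sequence \eqref{eq:rank} remain exact, $\dim R_\xi=2$, and $\dim Q_\xi\leq1$.
\item $F_\xi$ is a modification of $(S_Y)_\xi$, and it is semistable of degree zero on every component of $D_\xi$.
\end{enumerate}
Here (4) uses the openness of semistability \cite[Proposition~2.3.1]{HL}, and the rest follows from generic flatness and the usual constructibility statements. By (1), the map from $B_\xi$ to $B'=H^0(Y_\xi^\circ,\Ok)$ has kernel and cokernel of finite length. So Proposition~\ref{prop:add} and (3) give
$$\ehk(I_\xi,B')=d\,\ehk(I_\xi).$$

Fix $\xi$ of characteristic $p>0$, and omit it from the notation for bundles and divisors. The Frobenius pullback of the syzygy sequence is
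$$0\longrightarrow S_Y^{(q)}\longrightarrow\Ok^m\xrightarrow{(f_1^q,\dots,f_m^q)}\Ok(-qZ_Y)\longrightarrow0.$$
By Lemma~\ref{lma:colength},
$$\dim\big(B'/I_\xi^{[q]}B'\big)=\chi_D(S_Y^{(q)})+\chi_D(\Ok(-qZ_Y))-m\chi_D(\Ok).$$
By \eqref{eq:invariance} and \eqref{eq:frobRR},
\begin{align*}
\chi_D(S_Y^{(q)})&=\chi_D(F^{(q)})+\big(\ch_2(F)-\ch_2(S_Y)\big)q^2+O(q),\\
\chi_D(\Ok(-qZ_Y))&=-\tfrac12Z_Y^2\,q^2+O(q).
\end{align*}
Together with \eqref{eq:limit2}, this shows that $\varepsilon=\lim_{q\to\infty}\chi_D(F^{(q)})/q^2$ exists, and that
\begin{equation}\label{eq:defect}
\varepsilon=d\big(\ehk(I_\xi)-e_\infty(I)\big).
\end{equation}

If every $F^{(q)}$ is semistable on every component of $D$, then $\chi_D(F^{(q)})$ is bounded by Lemma~\ref{lma:bound}, and $\varepsilon=0$. Otherwise, let $q_0=p^n$ be the least power for which semistability fails on some component. By (4) we have $n\geq1$. It remains to show that $\varepsilon$ is comparable to $q_0^{-2}$, with constants independent of $\xi$.

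For the upper bound, let $b(q)$ be the largest absolute value of a slope of $F^{(q)}$ on a component of $D$, and let $g$ be the largest genus of a component. Applying Proposition~\ref{prop:SB} to the Harder--Narasimhan quotients, we get $b(pq)\leq pb(q)+2rg$. Since $b(q_0/p)=0$, it follows that
$$b(q)\leq2rg\Big(\frac q{q_0}+\frac q{pq_0}+\dots+1\Big)\leq\frac{4rgq}{q_0}\qquad\text{for }q\geq q_0.$$
Lemma~\ref{lma:bound} now gives $\varepsilon\leq C/q_0^2$, and $C$ is independent of $\xi$ by (2).

For the lower bound, choose a component $\Gamma$ of $D$ and a subbundle $G\subset F^{(q_0)}|_\Gamma$ of rank $u$ and degree at least $1$. Put $\beta=-r\Gamma^2\geq1$. For a power $q'$ of $p$, the Frobenius pullback of $G$ is a subbundle of the restriction of $H=F^{(q_0q')}$ to the thickened curve $q'\Gamma$. For $0\leq t\leq q'$, let $H_t\subset H(t\Gamma)$ be the sheaf of sections whose polar part lies in this subbundle. It is locally free: a frame is obtained from a frame of $H$ adapted to the subbundle, by dividing the first $u$ vectors by the $t$-th power of an equation of $\Gamma$. Moreover,
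$$H_t/H_{t-1}\cong G^{(q')}\otimes\Ok(t\Gamma)|_\Gamma,$$
where $G^{(q')}$ is the Frobenius pullback on $\Gamma$. For $t=\lfloor q'/\beta\rfloor$, formula \eqref{eq:elem} gives
$$\ch_2(H_t)-\ch_2(H)=tq'\deg G+\tfrac12ut^2\Gamma^2\geq tq'-\tfrac12\beta t^2\geq\tfrac12tq'.$$
We apply \eqref{eq:invariance} and \eqref{eq:frobRR} to $H^{(q)}$ and $H_t^{(q)}$. Since $\chi_D(H_t^{(q)})\geq0$, we obtain
$$(q_0q')^2\varepsilon=\lim_{q\to\infty}\frac{\chi_D(H^{(q)})}{q^2}\geq\tfrac12tq'.$$
Letting $q'\to\infty$ gives $\varepsilon\geq1/(2\beta q_0^2)$. In view of \eqref{eq:defect}, this proves \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
As above, we may enlarge $A$, and we may replace $k$ by its algebraic closure. Let $\mathfrak p_j$ be the primes of $R$ with $\dim R/\mathfrak p_j=2$. Let $\nu_j$ be the length of $R_{\mathfrak p_j}$, and let $R_j$ be the normalization of $R/\mathfrak p_j$.

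In a prime filtration of $R$, the quotient $R/\mathfrak p_j$ occurs $\nu_j$ times, and all other quotients have dimension at most one. The cokernel of $R/\mathfrak p_j\to R_j$ also has dimension at most one. Over a dense open subset of $\Spec A$, these exact sequences and dimension bounds persist in every fibre. By Proposition~\ref{prop:add},
$$\ehk(I_\xi)=\sum_j\nu_j\,\ehk\big((IR_j)_\xi\big).$$
Terms with $IR_j=R_j$ vanish, and Theorem~\ref{thm:geom} applies to the others. We put
\begin{equation}\label{eq:sum}
e_\infty(I)=\sum_j\nu_j\,e_\infty(IR_j).
\end{equation}
All the errors are non-negative. If they are not all zero, then \eqref{eq:main} holds with $n$ equal to the smallest of the exponents that occur.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sig}]
After localizing $R$, choose an $\m$-primary ideal $J$ generated by a regular sequence, and an element $u$ which generates the socle of $R/J$. These properties, and the fact that $f$ is a non-zerodivisor, persist over a dense open subset of the base. In a Gorenstein local ring, the $q$-th Frobenius splitting ideal is $(J^{[q]}:u^q)$. The description of the $F$-signature by colengths in \cite{BST} therefore gives
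\begin{align*}
\mathrm s(R_\xi,f^t)&=\lim_{q\to\infty}q^{-2}\dim R_\xi\big/\big(J^{[q]}:u^qf^{\lceil tq\rceil}\big)\\
&=\dim_k(R/J)-\lim_{q\to\infty}q^{-2}\dim R_\xi\big/\big(J^{[q]},u^qf^{\lceil tq\rceil}\big).
\end{align*}

Write $t=a/b$, and put $R'=R[y]/(y^b-f)$ and $I'=JR'+(uy^a)$. Then
$$R'_\xi/I_\xi'^{[q]}\cong\bigoplus_{j=0}^{b-1}R_\xi\big/\big(J^{[q]},u^qf^{\lceil(aq-j)/b\rceil}\big).$$
The exponents of $f$ differ from $\lceil tq\rceil$ by at most one. Changing the exponent by one changes the colength by at most $\dim R_\xi/(J^{[q]},f)=O(q)$. Hence
$$\mathrm s(R_\xi,f^t)=\dim_k(R/J)-\tfrac1b\,\ehk(I'_\xi),$$
and the corollary follows from Theorem~\ref{thm:main} applied to $(R',I')$.
\end{proof}

\section{Symmetric powers}\label{sec:sym}

\noindent It remains to identify \eqref{eq:sum} with the limit in Theorem~\ref{thm:sym}. A reduced algebra in characteristic zero stays reduced under field extensions, so we may assume that $k$ is algebraically closed. For a finite $R$-module $M$, put
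$$\lambda_t(M)=\dim_k\big(M\otimes_R\coker(\partial_f:R[T]_t\to R[T]_{t-1})\big).$$
Locally outside $V(I)$, a linear change of the variables turns $\partial_f$ into $\partial/\partial T_1$, which is surjective in characteristic zero. So $\lambda_t(M)$ is finite, and it depends only on $M$ near $V(I)$. For an exact sequence $M'\to M\to M''\to0$ we have $\lambda_t(M)\leq\lambda_t(M')+\lambda_t(M'')$.

\begin{lma}\label{lma:generic}
If the finite $R$-modules $M$ and $M'$ are isomorphic at the generic points of all two-dimensional components of $\Spec R$, then $\lambda_t(M)=\lambda_t(M')+O(t^{m-1})$.
\end{lma}

\begin{proof}
Clearing denominators, we find maps $M\to M'$ and $M'\to M$ whose cokernels have dimension at most one. It is thus enough to prove that $\lambda_t(Q)=O(t^{m-1})$ when $\dim Q\leq1$. By a prime filtration, we may assume that $Q=R/\mathfrak p$.

For modules of finite length the estimate is clear, since $R[T]_{t-1}$ has rank $O(t^{m-1})$. If $\dim Q=1$, then the normalization $\widetilde Q$ is isomorphic to an ideal of finite colength in $Q$, so it suffices to treat $\widetilde Q$. In each local ring of $\widetilde Q$, the ideal $I$ is generated by an element $h\neq0$, and a linear change of variables gives $\partial_f=h\,\partial/\partial T_1$. Hence
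$$\lambda_t(\widetilde Q)=\dim_k(\widetilde Q/I\widetilde Q)\cdot\operatorname{rank}R[T]_{t-1}=O(t^{m-1}).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
Since $R$ is reduced, Lemma~\ref{lma:generic} applies to $R$ and $\bigoplus R_j$. By \eqref{eq:sum}, we may then assume that we are in the setting of Theorem~\ref{thm:geom}. We use the notation of its proof.

Locally on $Y^\circ$, the derivation $\partial_f$ takes the form $h\,\partial/\partial T_1$, where $h$ is an equation of $Z_Y$. So the sequence
$$0\longrightarrow\Sym^tS_Y\longrightarrow\Sym^t(\Ok^m)\xrightarrow{\ \partial_f\ }\Sym^{t-1}(\Ok^m)\otimes\Ok(-Z_Y)\longrightarrow0$$
is exact. Its last two terms have rank $O(t^{m-1})$. Lemmas~\ref{lma:generic}, \ref{lma:colength} and~\ref{lma:invariance} give
\begin{align*}
d\,\lambda_t(R)&=\lambda_t(B)+O(t^{m-1})=\chi_D(\Sym^tS_Y)+O(t^{m-1})\\
&=\chi_D(\Sym^tF)+\chi(Y,\Sym^tF)-\chi(Y,\Sym^tS_Y)+O(t^{m-1}).
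\end{align*}
In characteristic zero, symmetric powers of semistable bundles are semistable \cite[Section~3.2]{HL}. Lemma~\ref{lma:bound} with $b=0$ therefore shows that $\chi_D(\Sym^tF)=O(t^{m-2})$. The bundles $F$ and $S_Y$ have rank $m-1$, so by \eqref{eq:symRR} and \eqref{eq:limit},
$$\lambda_t(R)=\frac{s_2(F)-s_2(S_Y)}d\cdot\frac{t^m}{m!}+O(t^{m-1})=e_\infty(I)\frac{t^m}{m!}+O(t^{m-1}).\qedhere$$
\end{proof}

\begin{thebibliography}{BLM}

\bibitem[BST]{BST} M. Blickle, K. Schwede and K. Tucker, \emph{$F$-signature of pairs and the asymptotic behavior of Frobenius splittings}, Adv. Math. 231 (2012).

\bibitem[Br1]{Br1} H. Brenner, \emph{A characteristic zero Hilbert--Kunz criterion for solid closure in dimension two}, Math. Res. Lett. 11 (2004).

\bibitem[Br2]{Br2} H. Brenner, \emph{The rationality of the Hilbert--Kunz multiplicity in graded dimension two}, Math. Ann. 334 (2006).

\bibitem[BC]{BC} H. Brenner and A. Caminata, \emph{The symmetric signature}, Comm. Algebra 45 (2017).

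\bibitem[BLM]{BLM} H. Brenner, J. Li and C. Miller, \emph{A direct limit for limit Hilbert--Kunz multiplicity for smooth projective curves}, J. Algebra 372 (2012).

\bibitem[CR]{CR} J. Castillo-Rey, \emph{Limit $F$-invariants of the simple singularities and the Fermat hypersurfaces}, arXiv:2609.39133.

\bibitem[GM]{GM} I. Gessel and P. Monsky, \emph{The limit as $p\to\infty$ of the Hilbert--Kunz multiplicity of $\sum x_i^{d_i}$}, arXiv:1007.2004.

\bibitem[HM]{HM} C. Han and P. Monsky, \emph{Some surprising Hilbert--Kunz functions}, Math. Z. 214 (1993).

\bibitem[Hu]{Hu} C. Huneke, \emph{Hilbert--Kunz multiplicity and the $F$-signature}, in: Commutative Algebra, Springer, 2013.

\bibitem[HL]{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem[La1]{La1} A. Langer, \emph{Chern classes of reflexive sheaves on normal surfaces}, Math. Z. 235 (2000).

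\bibitem[La2]{La2} A. Langer, \emph{Intersection theory and Chern classes on normal varieties}, J. Lond. Math. Soc. (2025).

\bibitem[La3]{La3} A. Langer, \emph{Intersection theory and Chern classes on normal varieties II}, arXiv:2611.21118.

\bibitem[Lt]{Lt} S. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).

\bibitem[Laz]{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[LP]{LP} Y. Liu and S. Pande, \emph{On positivity of the limit $F$-signature}, arXiv:2605.16636.

\bibitem[Moc]{Moc} T. Mochizuki, \emph{Kobayashi--Hitchin correspondence for tame harmonic bundles and an application}, Ast\'erisque 309 (2006).

\bibitem[Mon]{Mon} P. Monsky, \emph{The Hilbert--Kunz function}, Math. Ann. 263 (1983).

\bibitem[SB]{SB} N. I. Shepherd-Barron, \emph{Semi-stability and reduction mod $p$}, Topology 37 (1998).

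\bibitem[Sun]{Sun} X. Sun, \emph{Remarks on semistability of $G$-bundles in positive characteristic}, Compositio Math. 119 (1999).

\bibitem[Tr1]{Tr1} V. Trivedi, \emph{Semistability and Hilbert--Kunz multiplicities for curves}, J. Algebra 284 (2005).

\bibitem[Tr2]{Tr2} V. Trivedi, \emph{Hilbert--Kunz multiplicity and reduction mod $p$}, Nagoya Math. J. 185 (2007).

\bibitem[W]{W} J. Wahl, \emph{Second Chern class and Riemann--Roch for vector bundles on resolutions of surface singularities}, Math. Ann. 295 (1993).

\end{thebibliography}

\end{document}
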